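\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}

\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sumstar}{\sideset{}{^*}\sum}

\title[The sixth moment for almost all moduli]
{The sixth moment of Dirichlet $L$-functions for almost all moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the sixth moment of the Dirichlet $L$-functions of conductor
$q$, taken over a short segment of the critical line, has the conjectured
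asymptotic value for almost all admissible integers $q$, and also for almost
all primes $q$. The formula was previously known after summation over all
the moduli.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Let $q\ge3$ be an integer with $q\not\equiv2\pmod 4$, and let $\phi^*(q)$ be
the number of primitive characters modulo $q$. The subject of this paper is
the mean value
\[
 M(q,t)=\frac1{\phi^*(q)}\sumstar_{\chi\bmod q}|L(\tfrac12+it,\chi)|^6
\]
over these characters. Put
\[
 \fM(q)=42\,\fa(q)\frac{(\log q)^9}{9!},\qquad
 \fa(q)=\prod_{p\mid q}\Big(1-\frac1p\Big)^9
 \prod_{p\nmid q}\Big(1-\frac1p\Big)^4\Big(1+\frac4p+\frac1{p^2}\Big).
\]
The conjectures of Conrey, Farmer, Keating, Rubinstein and Snaith
\cite{CFKRS} (see also \cite[Conjecture 1]{CIS}) predict that, for fixed $t$,
\begin{equation}\label{eq:1.1}
 M(q,t)\sim\fM(q)\qquad(q\to\infty).
\end{equation}
The corresponding formula for the fourth moment at $t=0$ is known for
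individual moduli \cite{HB,Sou,You}. For the sixth moment, Huxley \cite{Hux}
deduced from the large sieve that
\[
 \sum_{q\le Q}\phi^*(q)M(q,0)\ll Q^2(\log Q)^9.
\]
Conrey, Iwaniec and Soundararajan \cite{CIS} showed that \eqref{eq:1.1} is
true after summation over all $q\le Q$ and integration over $t$ against a
fixed weight. Chandee, Li, Matom\"aki and Radziwi\l\l\ \cite{CLMR} removed
the integration. (These two papers work with even characters.) Their methods
need $q$ to run through all integers with a smooth weight. They give no
asymptotic formula for a typical single modulus, and none for the average
over prime moduli.

We obtain both of these. For large $Q$ write $\cL=\log Q$ and
\[
 \cQ=\{Q<q\le2Q:\ q\not\equiv2\ (\mathrm{mod}\ 4)\},\qquad
 \cP=\{Q<q\le 2Q:\ q\text{ prime}\}.
\]
Fix $T_0>0$ and $\eps>0$. All our results are unconditional.

\begin{theorem}\label{thm:1}
Let $\cS$ be either $\cQ$ or $\cP$, and let $I\subset[-T_0,T_0]$ be an
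interval of length $T>0$. Then
\[
 \frac1{|\cS|}\sum_{q\in\cS}\bigg|\frac1T\int_I M(q,t)\,dt-\fM(q)\bigg|
 \ll \cL^{17/2+\eps}+T^{-1}\cL^{8+\eps}.
\]
\end{theorem}

\noindent
We have $\fM(q)\gg\cL^{9}(\log\cL)^{-9}$. Hence, if $T\ge\cL^{-1+\delta}$
for some fixed $\delta>0$, then
\[
 \frac1T\int_I M(q,t)\,dt\sim\fM(q)
\]
for almost all $q\in\cQ$, and for almost all $q\in\cP$. The formula also
holds on average over any subset of positive relative density in $\cQ$ or
$\cP$. The interval may be only slightly longer than the mean spacing of the
zeros, but we cannot dispense with it. At a single point we obtain an upper
bound which is twice the conjectured value.

\begin{theorem}\label{thm:2}
Let $\cS$ be either $\cQ$ or $\cP$. For $|t|\le T_0$ we have
\[
 \frac1{|\cS|}\sum_{q\in\cS}\max\big(M(q,t)-2\fM(q),\,0\big)
 \ll\cL^{17/2+\eps}.
\]
\end{theorem}

\noindent
In particular $\sum_{q\in\cP}M(q,0)\ll|\cP|\cL^9$. The large sieve for
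prime moduli \cite{Wol} misses this bound by a factor $\log\log Q$.

Our last result concerns the ternary divisor function $d_3$. For $c\le2$ let
\begin{equation}\label{eq:1.2}
 8!\,\gamma(c)=c^8-420\rho^4+336\rho^5-168\rho^6-3\rho^8,
 \qquad\rho=\max(c-1,0).
\end{equation}

\begin{theorem}\label{thm:3}
Fix $A,\delta>0$ and a smooth function $w$, compactly supported in
$(0,\infty)$, with $\int|w|^2=1$. Let $Q^\delta\le x\le Q^{3/2-\delta}$.
For all but $O(Q\cL^{-A})$ primes $q\in\cP$ we have
\begin{multline*}
 \sum_{b=1}^{q-1}\bigg|\sum_{n\equiv b\bmod q}d_3(n)w\Big(\frac nx\Big)
 -\frac1{q-1}\sum_{q\nmid n}d_3(n)w\Big(\frac nx\Big)\bigg|^2\\
 =\fa(q)\,\gamma\Big(\frac{\log x}{\log q}\Big)x(\log q)^8
 +O(x\cL^{7+\eps}).
\end{multline*}
\end{theorem}

\noindent
This is the smoothed form of a conjecture that comes from the work of
Keating, Rodgers, Roditty-Gershon and Rudnick \cite{KRRR}; see
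\cite[Conjecture 1]{RS}. With $c=\log x/\log q$, it was known on average over
all $q$ for $c<5/3$ \cite{RS}, and for individual $q$ when $c<1$ \cite{RS} or
$2<c<3$ \cite{Ngu}.

The proofs depend on a coincidence of exponents. The mean square of a sum of
$d_3(n)\chi(n)$ of length $X$ is governed by the exponential sum of $d_3$ at
the fractions $u/q$. One of the three factors of $n$ is at least $n^{1/3}$,
and so that exponential sum can be described everywhere with an error of
about $X^{2/3}$. By Parseval's identity, this determines the mean square for
most $q$ near $Q$ as soon as $X^{2/3}$ is a little smaller than $Q$. The
approximate functional equation for $L(s,\chi)^3$ has length $Q^{3/2}$. Only
a thin range of $n$ is therefore left over, and the large sieve disposes of
it.

\vspace{1em}
\noindent{\bfseries Acknowledgements.}
The passage from a mean square over shifts to almost all moduli
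(Lemma~\ref{lem:3}) follows the idea used by Friedlander and Goldston
\cite{FG} for the variance of primes, on the generalized Riemann hypothesis.
For the treatment of such variances by the circle method, see Goldston and
Vaughan \cite{GV}. Their interpretation as a minor arc integral, which guides
Section~\ref{sec:4}, appears in Harper and Soundararajan \cite{HS}. The device
of shortening the approximate functional equation and bounding what remains
is taken from \cite{HB,Sou}.

\section*{Notation}

We write $d(n)$ for the divisor function, $c_r(n)$ for Ramanujan's sum,
$e(\alpha)=e^{2\pi i\alpha}$, and
$\widehat\Phi(\xi)=\int\Phi(y)e(-\xi y)\,dy$. A star restricts a sum to
primitive characters or to reduced residues. The $\ell^2$ norm of a sequence
and the $L^2[0,1]$ norm of a periodic function are both denoted by
$\|\cdot\|$. The letter $C$ stands for an absolute constant. Both $C$ and
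$\eps$ may change from line to line. Implied constants may depend on $\eps$
and $T_0$, and in Theorem~\ref{thm:3} on $A$, $\delta$ and $w$. We set
\[
 z=\exp\big((\log\cL)^2\big),\qquad Z=\exp\big((\log\cL)^5\big),\qquad
 X=Q^{3/2}Z^{-6}.
\]
We fix a smooth nondecreasing function $\eta$ with $\eta(y)=0$ for $y\le1/2$
and $\eta(y)=1$ for $y\ge1$. The following standard bounds, valid for
$1\le N\le Q^2$ and $n\le Q^2$, are used without comment:
\begin{gather*}
 \sum_{N\le m<2N}\frac{d(m)^2}m\ll\cL^3,\qquad
 \sum_{N\le m<2N}\frac{d_3(m)^2}m\ll\cL^8,\\
 \frac n{\phi(n)}+\sum_{p\mid n}\frac{\log p}p
 +\sum_{j\mid n}\frac{\mu(j)^2\log 2j}j\ll\cL^\eps .
\end{gather*}

\section{Some preliminary lemmas}\label{sec:2}

For a finite sequence $g$ let $S_g(\alpha)=\sum_ng(n)e(n\alpha)$, and define
\[
 U(k;g)=\frac1{\phi(k)}\sumstar_{u\bmod k}\Big|S_g\Big(\frac uk\Big)\Big|^2,
 \qquad
 V(k;g)=\frac1{\phi^*(k)}\sumstar_{\chi\bmod k}
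 \Big|\sum_ng(n)\chi(n)\Big|^2,
\]
the latter for $k\not\equiv2\pmod4$. By orthogonality,
\[
 U(k;g)=\frac1{\phi(k)^2}\sum_{\chi\bmod k}
 \Big|\sumstar_{u\bmod k}\overline\chi(u)S_g\Big(\frac uk\Big)\Big|^2 .
\]
Let $U_0(k;g)\ge0$ be the contribution of the imprimitive characters to the
right side. Evaluating the Gauss sums of the primitive ones, we get
\begin{equation}\label{eq:2.1}
 U(k;g)=\beta(k)V(k;g)+U_0(k;g),\qquad
 \beta(k)=\frac{k\phi^*(k)}{\phi(k)^2}
 =\prod_{p\,\|\,k}\Big(1-\frac1{(p-1)^2}\Big).
\end{equation}
In particular $V(k;g)\ll U(k;g)$.

\begin{lemma}\label{lem:1}
Let $g$ be supported on $1\le n\le N$.

\noindent{\rm(i)} For $K\ge1$ and any positive integer $m$,
\[
 \sum_{k\le K,\ m\mid k}\phi(k)U(k;g)\ll(N+K^2/m)\|g\|^2 .
\]
{\rm(ii)} If $N\le Q^{7/4}$ and $\cS$ is $\cQ$ or $\cP$, then
\[
 \sum_{q\in\cS}V(q;g)\ll|\cS|\cL^\eps\|g\|^2 .
\]
\end{lemma}

\begin{proof}
The fractions in (i) are at least $m/K^2$ apart modulo $1$, so (i) is the
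large sieve inequality \cite[Theorem 7.7]{IK}. It implies (ii) for $\cQ$. For
$\cP$ we use a theorem of Wolke \cite{Wol} (see also \cite[Section 3]{Bai}):
if $K\ge10$, $0<\delta<1$ and $N=K^{1+\delta}$, then
\[
 \sum_{p\le K}\sum_{u=1}^{p-1}\Big|S_g\Big(\frac up\Big)\Big|^2
 \ll\frac1{1-\delta}\,\frac{K^2\log\log K}{\log K}\,\|g\|^2 .
\]
Take $K=2Q$ and $\delta=3/4$.
\end{proof}

We call an integer \emph{rough} if all its prime factors exceed $z$.

\begin{lemma}\label{lem:2}
Let $1\le K\le Q$. Suppose that $g$ is supported on $1\le n\le X$ and that
$g(n)\ll d(n)^2n^{-1/2}$. Then
\[
 \sum_{\substack{K<k\le2K\\ k\text{ rough}}}U_0(k;g)
 \ll\Big(\frac XK+\frac Kz\Big)\cL^C .
\]
\end{lemma}

\begin{proof}
Let $\chi$ be induced by the primitive character $\chi'$ modulo $k'$, where
$k=mk'$ and $m>1$. Then $m>z$. Removing the condition $(u,m)=1$ by M\"obius
inversion gives
\[
 \sumstar_{u\bmod k}\overline\chi(u)S_g\Big(\frac uk\Big)
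 =\tau(\overline{\chi'})\sum_{j\mid m}j\,\mu\Big(\frac mj\Big)
 \overline{\chi'}\Big(\frac mj\Big)\sum_ng(jn)\chi'(n),
\]
where the Gauss sum has modulus $\sqrt{k'}$. Also
$\sum_n|g(jn)|^2\ll d(j)^4j^{-1}\cL^C$. We apply Cauchy's inequality in $j$,
and then the multiplicative large sieve \cite[Theorem 7.13]{IK} to the sum
over $k'\le2K/m$ and $\chi'$. The sum in the lemma is
\[
 \ll\frac{\cL^C}{K^2}\sum_{z<m\le2K}\frac Km\,d(m)\sum_{j\mid m}
 j\,d(j)^4\Big(\frac Xj+\frac{K^2}{m^2}\Big)
 \ll\cL^C\sum_{z<m\le2K}d(m)^6\Big(\frac X{Km}+\frac K{m^2}\Big),
\]
which suffices.
\end{proof}

For a continuous function $H$ of period $1$, write
\[
 D(k;H)=\frac1{\phi(k)}\sumstar_{u\bmod k}H\Big(\frac uk\Big)
 -\int_0^1H(\alpha)\,d\alpha .
\]

\begin{lemma}\label{lem:3}
If $H(\alpha)=\sum_{|h|\le X}b_he(h\alpha)$, then
\[
 \sum_{k\le2Q}|D(k;H)|\ll X^{1/2}\cL^C\|H\| .
\]
\end{lemma}

\begin{proof}
We have $D(k;H)=\phi(k)^{-1}\sum_{h\ne0}b_hc_k(h)$, and $|c_k(h)|\le(k,h)$.
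Since $\sum_{k\le2Q}(k,h)/\phi(k)\ll d(|h|)\cL^2$ for $h\neq0$, the sum in
the lemma is $\ll\cL^2\sum_{h\ne0}|b_h|d(|h|)$. Now use Cauchy's inequality
and Parseval's identity.
\end{proof}

Let $1/2\le x_1$ and $2x_1\le x_2\le X$, and put $\lambda=\log(x_2/x_1)$. By a
\emph{weight} we mean a smooth complex function $\Phi$, supported in
$[x_1,x_2]$, such that
\[
 \Phi^{(j)}(y)\ll y^{-1/2-j}\qquad(j=0,1,2).
\]

\begin{lemma}\label{lem:4}
Let $\Phi$ be a weight, let $K>0$, and put $\varrho(K)=\min(1,x_2/K,K/x_1)$.
Then
\[
 \frac1K\sum_{\ell\ne0}\Big|\widehat\Phi\Big(\frac\ell K\Big)\Big|^2
 =\int_0^K|\Phi(y)|^2\,dy+O(\varrho(K)).
\]
\end{lemma}

\begin{proof}
If $K\ge x_2$, use Parseval's identity on $[0,K]$ and the bound
$\widehat\Phi(0)\ll x_2^{1/2}$. If $K\le x_1$, use the bound
$\widehat\Phi(\xi)\ll x_1^{-1/2}|\xi|^{-1}$, which comes from an integration
by parts.

In the remaining case put $\Phi_2(y)=\Phi(y)\eta(y/K)$ and
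$\Phi_1=\Phi-\Phi_2$. Then
\[
 \widehat\Phi_1(0)\ll K^{1/2},\qquad
 \widehat\Phi_1(\xi)\ll|\xi|^{-1/2},\qquad
 \widehat\Phi_2(\xi)\ll K^{-1/2}|\xi|^{-1}.
\]
(For the second bound, integrate by parts in the range $y>1/|\xi|$.) Thus the
terms involving $\widehat\Phi_2$ contribute $O(1)$. Since $\Phi_1$ is
supported in $[0,K]$, Parseval's identity shows that the other terms
contribute $\int|\Phi_1|^2+O(1)=\int_0^K|\Phi|^2+O(1)$.
\end{proof}

Our last lemma expands $d_3$ in Ramanujan sums. For positive $y_1,y_2,y_3$ let
\begin{gather*}
 \omega_0(y_1,y_2,y_3)=\eta(y_3/y_1)\,\eta(y_3/y_2),\\
 \omega(y_1,y_2,y_3)=\frac{\omega_0(y_1,y_2,y_3)}
 {\omega_0(y_1,y_2,y_3)+\omega_0(y_2,y_3,y_1)+\omega_0(y_3,y_1,y_2)} .
\end{gather*}
The denominator is at least $1$. We have $0\le\omega\le1$, and
\begin{equation}\label{eq:2.2}
 \omega=0\ \text{ if }\ y_3\le\tfrac12\max(y_1,y_2),\qquad
 \omega=1\ \text{ if }\ y_3\ge2\max(y_1,y_2).
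\end{equation}
For $(r,k)=1$ and $y>0$ define
\begin{equation}\label{eq:2.3}
 p_{r,k}(y)=3\sum_{\substack{r\mid n_1n_2\\(n_1n_2,k)=1}}
 \frac1{n_1n_2}\,\omega\Big(n_1,n_2,\frac y{n_1n_2}\Big).
\end{equation}

\begin{lemma}\label{lem:5}
If $(n,k)=1$, then
\[
 d_3(n)=\sum_{(r,k)=1}c_r(n)p_{r,k}(n).
\]
We have $p_{r,k}(y)=0$ for $r>(2y)^{2/3}$, and
\[
 y^jp_{r,k}^{(j)}(y)\ll\frac{d(r)\cL^2}r\qquad(y\le X,\ j=0,1,2).
\]
\end{lemma}

\begin{proof}
The three cyclic shifts of $\omega$ add up to $1$, so
\[
 d_3(n)=3\sum_{n_1n_2\mid n}\omega\Big(n_1,n_2,\frac n{n_1n_2}\Big).
\]
Here $m=n_1n_2$ is prime to $k$. Detect the condition $m\mid n$ by
$m^{-1}\sum_{r\mid m}c_r(n)$ to get the expansion. By \eqref{eq:2.2}, a
nonzero term in \eqref{eq:2.3} has $y/m\ge\frac12m^{1/2}$, that is,
$m\le(2y)^{2/3}$. Finally $y_3^j\,\partial^j\omega/\partial y_3^j\ll1$, and
the sum of $d(m)/m$ over the multiples $m\le X$ of $r$ is $O(d(r)\cL^2/r)$.
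\end{proof}

\section{First stage of the proofs}\label{sec:3}

We call a function $E(q)$ \emph{negligible} if
$\sum_{q\in\cQ}|E(q)|\ll Qz^{-1}\cL^C$, and we write $\approx$ for equality up
to a negligible function. All three theorems will be derived from the
following result.

\begin{proposition}
Let $W$ be a weight and let $a(n)=d_3(n)W(n)$. For $q\in\cQ$,
\begin{equation}\label{eq:3.1}
 V(q;a)\approx\fa(q)(\log q)^8\int_0^\infty|W(y)|^2\,
 \gamma\Big(\frac{\log y}{\log q}\Big)dy+O(\lambda\cL^{7+\eps}).
\end{equation}
\end{proposition}

The proof occupies this section and the next. Note that $\|a\|^2\ll\cL^9$.

Write $q=q_0q_1$, where $q_1$ is rough and $q_0$ has no prime factor larger
than $z$. If $q_0>Z$, then $q_0$ has a divisor $m$ in $(Z,Zz]$. By Rankin's
method with $\sigma=1/\log z$, the sum of $1/m$ over all possible $m$ is at
most
\[
 Z^{-\sigma}\prod_{p\le z}(1-p^{\sigma-1})^{-1}\ll z^{-1}.
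\]
So there are $O(Q/z)$ such moduli $q$, and Lemma~\ref{lem:1}(i) shows that
they contribute
\[
 \ll Q^{-1}\cL^C\sum_m\Big(X+\frac{Q^2}m\Big)\ll Qz^{-1}\cL^C
\]
to $\sum_qV(q;a)$. From now on we may assume that $q_0\le Z$. For prime $q$ we
have $q_0=1$.

The primitive characters modulo $q$ are the products of primitive characters
modulo $q_0$ and $q_1$. Thus
\begin{equation}\label{eq:3.2}
 V(q;a)=\frac1{\phi^*(q_0)}\sumstar_{\psi\bmod q_0}V(q_1;a\psi).
\end{equation}
We fix $q_0$ and $\psi$, put $K=Q/q_0$, and let $q_1$ run over the rough
integers in $(K,2K]$. Our estimates will be uniform in $\psi$. An error whose
absolute values have sum $O(Kz^{-1}\cL^C)$ over $q_1$ is negligible once we
average over $\psi$ and sum over $q_0$.

Since $X\le K^2$, Lemma~\ref{lem:1}(i) gives
\begin{equation}\label{eq:3.3}
 \sum_{q_1}U(q_1;g)\ll K\|g\|^2
\end{equation}
for any $g$ supported on $1\le n\le X$. We have $\beta(q_1)=1+O(1/z)$ and
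$X/K\le K/z$. Hence \eqref{eq:2.1}, \eqref{eq:3.3} and Lemma~\ref{lem:2} yield
\begin{equation}\label{eq:3.4}
 \sum_{q_1}|V(q_1;a\psi)-U(q_1;a\psi)|\ll Kz^{-1}\cL^C .
\end{equation}

Next we insert the expansion of Lemma~\ref{lem:5} and discard the $r$ that
have many divisors. Let
\[
 \cR=\{r\le(2X)^{2/3}:\ (r,q_0)=1,\ d(r)\le z\},\qquad W_r=Wp_{r,q_0},
\]
\[
 f(n)=\psi(n)\sum_{r\in\cR}c_r(n)W_r(n).
\]
Then
\[
 a(n)\psi(n)-f(n)\ll\frac{\cL^2}{z\,n^{1/2}}
 \sum_{r\le X}\frac{(r,n)d(r)^2}r\ll\frac{d(n)^3\cL^6}{z\,n^{1/2}},
\]
so that $\|a\psi-f\|\ll z^{-1}\cL^C$. By \eqref{eq:3.3} and Cauchy's
inequality,
\begin{equation}\label{eq:3.5}
 \sum_{q_1}|U(q_1;a\psi)-U(q_1;f)|\ll Kz^{-1}\cL^C,\qquad
 \|f\|^2=\|a\psi\|^2+O(z^{-1}\cL^C).
\end{equation}

Let $\Theta$ be the set of rationals $\theta=\nu/(rq_0)$ with $r\in\cR$,
$\nu\in\mathbb Z$ and $(\nu,rq_0)=1$. Because $\psi$ is primitive and
$(r,q_0)=1$, the function $\psi(n)c_r(n)$ is a linear combination of the
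$e(\nu n/(rq_0))$, with $\nu$ running over the reduced residues modulo $rq_0$
and all coefficients of modulus $q_0^{-1/2}$. Poisson summation therefore
gives
\[
 F(\alpha):=S_f(\alpha)=\sum_{\theta\in\Theta}F_\theta(\alpha),\qquad
 |F_\theta(\alpha)|=q_0^{-1/2}\big|\widehat W_r(\theta-\alpha)\big| .
\]
Split $W_r$ smoothly into dyadic pieces and integrate by parts twice. In view
of Lemma~\ref{lem:5},
\begin{equation}\label{eq:3.6}
 F_\theta(\alpha)\ll z\cL^2\sum_N\Delta_N(\theta),\qquad
 \Delta_N(\theta)=\frac{N^{1/2}}{r\,(1+N|\theta-\alpha|)^2},
\end{equation}
where $N$ runs over the powers of $2$ with $r^{3/2}\ll N\ll X$.

We now show that a single term dominates $F(\alpha)$. Among the
$\theta\in\Theta$ with $r\le X^{1/3}$, let $\theta_*$ be one nearest to
$\alpha$. We claim that
\begin{equation}\label{eq:3.7}
 E(\alpha):=\sum_{\theta\ne\theta_*}|F_\theta(\alpha)|\ll Z^2X^{1/6}.
\end{equation}
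If $r>X^{1/3}$, then $\Delta_N(\theta)\le N^{1/2}/r\ll X^{1/6}$. If
$r\le X^{1/3}$ and $\theta\ne\theta_*$, then
\[
 |\theta-\alpha|\ge\tfrac12|\theta-\theta_*|\ge(2q_0rX^{1/3})^{-1},
\]
and so $\Delta_N(\theta)\le r^{-1}|\theta-\alpha|^{-1/2}\ll q_0^{1/2}X^{1/6}$.
Now consider the $\theta\ne\theta_*$ with $R\le r<2R$, where $R\ll N^{2/3}$.
They are at least $(4q_0R^2)^{-1}$ apart. We use the bound just obtained for
the nearest of them on each side of $\alpha$. The others contribute to
$\sum_\theta\Delta_N(\theta)$ an amount
\[
 \ll\frac{N^{1/2}}R\sum_{j\ge1}\Big(1+\frac{jN}{4q_0R^2}\Big)^{-2}
 \ll\frac{q_0R}{N^{1/2}}\ll q_0X^{1/6}.
\]
There are $O(\cL^2)$ dyadic pairs $(N,R)$, so \eqref{eq:3.6} gives
$E(\alpha)\ll q_0z\cL^4X^{1/6}$. This proves \eqref{eq:3.7}.

Define
\[
 G(\alpha)=\sum_{\theta\in\Theta}|F_\theta(\alpha)|^2,\qquad H=|F|^2-G .
\]
The function $G$ is continuous, has period $1$, and does not depend on $\psi$.
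Each $|\widehat W_r|^2$ is the Fourier transform of a function supported in
$[-X,X]$. On unfolding the sum over $\nu$, we see that the $h$-th Fourier
coefficient of $G$ vanishes for $|h|>X$, and that
\begin{equation}\label{eq:3.8}
 \int_0^1G(\alpha)\,d\alpha
 =\sum_{r\in\cR}\frac{\phi(rq_0)}{q_0}\int_0^\infty|W_r(y)|^2dy\ll\cL^C .
\end{equation}
So $H$ is a trigonometric polynomial of degree at most $X$. Since
$|F_\theta|\le G^{1/2}$ for every $\theta$, we have
\[
 \big||F|^2-|F_{\theta_*}|^2\big|\le E\,(|F|+G^{1/2}),\qquad
 0\le G-|F_{\theta_*}|^2\le E\,G^{1/2}.
\]
Thus $|H|\le E\,(|F|+2G^{1/2})$. From \eqref{eq:3.5}, \eqref{eq:3.7} and
\eqref{eq:3.8} we get $\|H\|\ll Z^2X^{1/6}\cL^C$, and Lemma~\ref{lem:3} gives
\begin{equation}\label{eq:3.9}
 \sum_{q_1}|D(q_1;H)|\ll Z^2X^{2/3}\cL^C=QZ^{-2}\cL^C\ll Kz^{-1}\cL^C .
\end{equation}
This is the step that dictates the size of $X$.

By definition, $U(q_1;f)=\|f\|^2+D(q_1;G)+D(q_1;H)$. Together with
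\eqref{eq:3.2}, \eqref{eq:3.4}, \eqref{eq:3.5} and \eqref{eq:3.9}, this shows
that
\begin{equation}\label{eq:3.10}
 V(q;a)\approx\sum_{(n,q_0)=1}d_3(n)^2|W(n)|^2+D(q_1;G).
\end{equation}

\section{Second stage of the proofs}\label{sec:4}

We evaluate the right side of \eqref{eq:3.10} for each $q\in\cQ$ with
$q_0\le Z$.

For the first term, write the function $d_3(n)^21_{(n,q_0)=1}$ as $d_9*g$. The
Euler factor of $g$ at $p$ is $(1-p^{-s})^9$ if $p\mid q_0$. Otherwise it is
$(1-p^{-s})^4(1+4p^{-s}+p^{-2s})$, which has no term in $p^{-s}$. Hence
\[
 \sum_m\frac{g(m)}m=\fa(q_0),\qquad\sum_m\frac{|g(m)|\log2m}m\ll\cL^\eps .
\]
Since $\sum_{n\le y}d_9(n)=y(\log y)^8/8!+O(y\cL^7)$ for $1/2\le y\le X$, the
sum of $d_3(n)^2$ over $n\le y$ with $(n,q_0)=1$ is
$\fa(q_0)y(\log y)^8/8!+O(y\cL^{7+\eps})$. Partial summation gives
\begin{equation}\label{eq:4.1}
 \sum_{(n,q_0)=1}d_3(n)^2|W(n)|^2
 =\frac{\fa(q_0)}{8!}\int_0^\infty|W(y)|^2(\log y)^8dy
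 +O(\lambda\cL^{7+\eps}).
\end{equation}

We turn to the second term. By \eqref{eq:3.8},
$D(q_1;G)=\sum_{r\in\cR}D_r$, where
\[
 D_r=\frac1{q_0\phi(q_1)}\sumstar_{u\bmod q_1}\
 \sum_{\substack{\nu\in\mathbb Z\\(\nu,rq_0)=1}}
 \Big|\widehat W_r\Big(\frac\nu{rq_0}-\frac u{q_1}\Big)\Big|^2
 -\frac{\phi(rq_0)}{q_0}\int_0^\infty|W_r|^2 .
\]
We shall compare $D_r$ with
\[
 D_r'=-\frac{\phi(rq_0)}{q_0}\int_{rq}^\infty|W_r|^2
 \ll\frac{d(r)^2\cL^5}r .
\]
By Lemma~\ref{lem:5}, the function $rW_r/(d(r)\cL^2)$ is a weight, so
Lemma~\ref{lem:4} applies to it.

Suppose first that $(r,q_1)=1$. Then $\ell=\nu q_1-urq_0$ runs exactly once
over the integers prime to $rq$, and the argument of $\widehat W_r$ is
$\ell/(rq)$. By M\"obius inversion and Lemma~\ref{lem:4}, the first term of
$D_r$ equals
\[
 \frac{rq_1}{\phi(q_1)}\sum_{j\mid rq}\frac{\mu(j)}j
 \bigg\{\int_0^{rq/j}|W_r|^2
 +O\Big(\frac{d(r)^2\cL^4}{r^2}\varrho\Big(\frac{rq}j\Big)\Big)\bigg\}.
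\]
We replace the upper limit $rq/j$ by $rq$ and use
\[
 \frac{rq_1}{\phi(q_1)}\sum_{j\mid rq}\frac{\mu(j)}j=\frac{\phi(rq_0)}{q_0},
 \qquad\frac{q_1}{\phi(q_1)}\ll1 .
\]
This gives
\begin{equation}\label{eq:4.2}
 D_r-D_r'\ll\frac{d(r)^2\cL^4}r\sum_{j\mid rq}\frac{\mu(j)^2}j
 \bigg\{\varrho\Big(\frac{rq}j\Big)
 +\int_{[x_1,x_2]\cap[rq/j,\,rq]}\frac{dy}y\bigg\}.
\end{equation}
To sum this over $r$, write $j=j_1j_2$ with $j_1\mid r$ and $j_2\mid q$, and
put $r=j_1r'$. A dyadic dissection shows that
\[
 \sum_{r'\le X}\frac{d(r')^2}{r'}\varrho\Big(\frac{r'q}{j_2}\Big)
 \ll\lambda\cL^3 .
\]
For a given $y$ in the integral, $r'$ lies in $[y/(j_1q),\,yj_2/q]$, and the
sum of $d(r')^2/r'$ over this range is $O(\cL^3\log2j_1j_2)$. The sum of
\eqref{eq:4.2} over $r$ is therefore
\[
 \ll\lambda\cL^7\sum_{j_1}\frac{d(j_1)^2\log2j_1}{j_1^2}
 \sum_{j_2\mid q}\frac{\mu(j_2)^2\log2j_2}{j_2}\ll\lambda\cL^{7+\eps}.
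\]

Suppose next that $m=(r,q_1)>1$. The argument of $\widehat W_r$ now has the
form $\ell m/(rq)$ with $\ell\in\mathbb Z$. It is not zero, because
$rq_0\le2QZ^{-3}<q_1$. Each $\ell$ determines $u$ modulo $q_1/m$, and so occurs
at most $m$ times. Lemma~\ref{lem:4} with $K=rq/m$ gives
$D_r\ll d(r)^2\cL^5/r$. Each such $r$ is a multiple of one of the $O(\cL)$
primes dividing $q_1$, and these primes exceed $z$. Hence these $r$ contribute
$O(z^{-1}\cL^C)$ to both $\sum D_r$ and $\sum D_r'$.

The $r$ with $d(r)>z$ also contribute $O(z^{-1}\cL^C)$ to $\sum D_r'$, and
$D_r'=0$ for $r>X/q$. We conclude that
\begin{equation}\label{eq:4.3}
 D(q_1;G)=-\int_q^\infty|W(y)|^2\,\Sigma(y)\,dy+O(\lambda\cL^{7+\eps}),
\end{equation}
where
\[
 \Sigma(y)=\frac{\phi(q_0)}{q_0}
 \sum_{\substack{r\le y/q\\(r,q_0)=1}}\phi(r)\,p_{r,q_0}(y)^2 .
\]

It remains to evaluate $\Sigma(y)$ for $q\le y\le X$. Put $Y=\log y$ and
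$R=y/q$, and observe that $0\le\log R\le Y/3$. For $v_1,v_2\ge0$ let
$\Pi(v_1,v_2)$ be three times the area of the region
\begin{equation}\label{eq:4.4}
 u_1\ge v_1,\qquad u_2\ge v_2,\qquad 2u_1+u_2\le Y,\qquad u_1+2u_2\le Y .
\end{equation}
The function $\Pi$ is $O(\cL^2)$ and has Lipschitz constant $O(\cL)$. For
positive integers $m_1,m_2$ we have
\begin{equation}\label{eq:4.5}
 3\sum_{m_1\mid n_1,\ m_2\mid n_2}
 \frac{\omega(n_1,n_2,y/(n_1n_2))}{n_1n_2}
 =\frac{\Pi(\log m_1,\log m_2)+O(\cL)}{m_1m_2}.
\end{equation}
Indeed, put $u_i=\log n_i$. By \eqref{eq:2.2}, $\omega$ lies between the
indicator functions of the regions \eqref{eq:4.4} with $Y$ replaced by
$Y-\log2$ and by $Y+\log2$. These regions are convex, and the sum of $1/n$
over any interval in $[1,\infty)$ differs from the integral by $O(1)$. Summing
over one variable at a time gives \eqref{eq:4.5}.

We apply \eqref{eq:4.5} to \eqref{eq:2.3} by means of the identity
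\[
 1_{r\mid n_1n_2}=\sum_{\ell r_1r_2=r}\mu(\ell)\,
 1_{\ell r_1\mid n_1}\,1_{\ell r_2\mid n_2}.
\]
To check it, let $r=p^i$ and $p^{a_1}\|n_1$, $p^{a_2}\|n_2$. The terms with
$\ell=1$ count the integers in $[\max(0,i-a_2),\min(i,a_1)]$, and those with
$\ell=p$ subtract the number of these integers other than the first. The
interval is nonempty exactly when $a_1+a_2\ge i$.

The conditions $(n_i,q_0)=1$ are removed by M\"obius inversion over divisors
$j_i$ of $q_0$, and we use \eqref{eq:4.5} with $m_i=j_i\ell r_i$. Deleting
$j_1,j_2,\ell$ from the arguments of $\Pi$ changes it by
$O(\cL\log2j_1j_2\ell)$. Hence
\[
 r\,p_{r,q_0}(y)=\frac{\phi(q_0)^2}{q_0^2}\sum_{\ell r_1r_2=r}
 \frac{\mu(\ell)}\ell\,\Pi(\log r_1,\log r_2)+O(d(r)\cL^{1+\eps}).
\]
The main term here is $O(d(r)\cL^{2+\eps})$. It follows that
\begin{equation}\label{eq:4.6}
 \Sigma(y)=\frac{\phi(q_0)^5}{q_0^5}\,\Sigma_1+O(\cL^{7+\eps}),
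\end{equation}
where
\[
 \Sigma_1=\sum_{\substack{r\le R\\(r,q_0)=1}}\frac{\phi(r)}{r^2}
 \sum_{\substack{\ell r_1r_2=r\\ \ell'r_3r_4=r}}
 \frac{\mu(\ell)\mu(\ell')}{\ell\ell'}\,
 \Pi(\log r_1,\log r_2)\,\Pi(\log r_3,\log r_4).
\]

Consider the multiple Dirichlet series obtained from $\Sigma_1$ by dropping
the condition $r\le R$ and replacing the two factors $\Pi$ by
$r^{-s_0}r_1^{-s_1}r_2^{-s_2}r_3^{-s_3}r_4^{-s_4}$. Its Euler factor at
$p\nmid q_0$ is
\[
 1+p^{-1-s_0}(p^{-s_1}+p^{-s_2})(p^{-s_3}+p^{-s_4})+\cdots,
\]
where the absolute values of the omitted terms have sum $O(p^{-3/2})$ if all
$\Re s_i\ge-1/20$. The series therefore factors as
\[
 \prod_{i=1,2}\ \prod_{j=3,4}\zeta(1+s_0+s_i+s_j)\cdot
 \sum_{\mathbf m}\frac{g(\mathbf m)}{m_0^{s_0}\cdots m_4^{s_4}},
\]
with a new multiplicative function $g$ of $\mathbf m=(m_0,\dots,m_4)$ that
satisfies
\begin{equation}\label{eq:4.7}
 \sum_{\mathbf m}|g(\mathbf m)|\log(2m_0\cdots m_4)
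 \ll\prod_{p\mid q_0}\Big(1+\frac1p\Big)^4
 \Big(1+\sum_{p\mid q_0}\frac{\log p}p\Big)\ll\cL^\eps .
\end{equation}
When all $s_i=0$, the Euler factor at $p\nmid q_0$ equals
\[
 \sum_{i\ge0}\frac{\phi(p^i)}{p^{2i}}\Big(i+1-\frac ip\Big)^2
 =1+\frac4p+\frac1{p^2}.
\]
Consequently
\begin{equation}\label{eq:4.8}
 \frac{\phi(q_0)^5}{q_0^5}\sum_{\mathbf m}g(\mathbf m)=\fa(q_0).
\end{equation}
Comparing coefficients in the factorization, we find that $\Sigma_1$ equals
\[
 \sum_{\mathbf m}g(\mathbf m)\sum_{m_0k_1k_2k_3k_4\le R}
 \frac{\Pi(\log m_1k_1k_2,\log m_2k_3k_4)\,
 \Pi(\log m_3k_1k_3,\log m_4k_2k_4)}{k_1k_2k_3k_4}.
\]
Replacing all the $m_i$ by $1$ alters the inner sum by
$O(\cL^7\log2m_0\cdots m_4)$. Replacing the resulting sum by an integral
alters it by a further $O(\cL^7)$. Thus \eqref{eq:4.6}--\eqref{eq:4.8} give
\begin{equation}\label{eq:4.9}
 \Sigma(y)=\fa(q_0)J(Y,\log R)+O(\cL^{7+\eps}),
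\end{equation}
where
\[
 J(Y,\rho)=\int_{\substack{u_1,\dots,u_4\ge0\\u_1+\dots+u_4\le\rho}}
 \Pi(u_1+u_2,u_3+u_4)\,\Pi(u_1+u_3,u_2+u_4)\,d\mathbf u .
\]

We compute $J$ for $\rho\le Y/3$. When $v_1=v_2=0$, the region
\eqref{eq:4.4} has area $Y^2/6$. For $v_i\le Y/3$ its part with $u_i<v_i$ has
area $Yv_i/2-v_i^2/4$, and these two parts overlap in a rectangle of area
$v_1v_2$. So, with $s=v_1+v_2$,
\[
 \Pi(v_1,v_2)=b(s)+\tfrac32v_1v_2,\qquad
 b(s)=\tfrac12Y^2-\tfrac32Ys+\tfrac34s^2 .
\]
Write $u_i=st_i$ with $\sum t_i=1$. Then $d\mathbf u$ is $\frac16s^3ds$ times
the uniform probability measure on the simplex, for which
$t_1^{n_1}\cdots t_4^{n_4}$ has mean $6\prod n_i!\big/(3+\sum n_i)!$. It
follows that $(t_1+t_2)(t_3+t_4)$ and $(t_1+t_3)(t_2+t_4)$ each have mean
$1/5$, and that their product has mean $17/420$. Therefore
\[
 J(Y,\rho)=\frac16\int_0^\rho
 \Big(b(s)^2+\frac35\,b(s)s^2+\frac{51}{560}\,s^4\Big)s^3\,ds,
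\]
that is,
\[
 8!\,J(Y,\rho)=420Y^4\rho^4-2016Y^3\rho^5+3696Y^2\rho^6-3024Y\rho^7
 +927\rho^8 .
\]
In particular $8!\,J(1+\rho,\rho)=420\rho^4-336\rho^5+168\rho^6+3\rho^8$. By
homogeneity and \eqref{eq:1.2},
\[
 \frac{(\log y)^8}{8!}-1_{y\ge q}\,J\Big(\log y,\log\frac yq\Big)
 =(\log q)^8\,\gamma\Big(\frac{\log y}{\log q}\Big).
\]
Finally, $\fa(q_0)=\fa(q)+O(\cL/z)$. The Proposition now follows from
\eqref{eq:3.10}, \eqref{eq:4.1}, \eqref{eq:4.3} and \eqref{eq:4.9}.

\section{Completion of the proofs of Theorems \ref{thm:1}--\ref{thm:3}}
\label{sec:5}

Theorem~\ref{thm:3} is immediate. Take $W(y)=x^{-1/2}w(y/x)$, so that
$\lambda\ll1$. For prime $q$, the variance in the theorem equals
$\frac{q-2}{q-1}\,xV(q;a)$. On the support of $W$ we have
$\gamma(\log y/\log q)=\gamma(\log x/\log q)+O(1/\cL)$. The negligible term in
\eqref{eq:3.1} exceeds $1$ in absolute value for $O(Qz^{-1}\cL^C)$ moduli, and
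this number is $O(Q\cL^{-A})$.

We turn to Theorems~\ref{thm:1} and~\ref{thm:2}. Write
\[
 \langle\,\cdot\,\rangle=\frac1{|\cS|}\sum_{q\in\cS}\frac1{\phi^*(q)}
 \sumstar_{\chi\bmod q}(\,\cdot\,).
\]
Let $\chi$ be primitive modulo $q$, with $\chi(-1)=(-1)^\kappa$ and
$\kappa\in\{0,1\}$. The functional equation reads
$L(s,\chi)=\cX(s)L(1-s,\overline\chi)$, where
\[
 \cX(s)=\epsilon_\chi\Big(\frac q\pi\Big)^{1/2-s}
 \frac{\Gamma((1-s+\kappa)/2)}{\Gamma((s+\kappa)/2)},\qquad|\epsilon_\chi|=1 .
\]
Let $s=\frac12+it$ with $|t|\le T_0$, so that $|\cX(s)|=1$. The approximate
functional equation \cite[Theorem 5.3]{IK}, applied to $L(s,\chi)^3$, is
\begin{equation}\label{eq:5.1}
 L(s,\chi)^3=P+\cX(s)^3\,\overline P,\qquad
 P=\sum_{n\ge1}\frac{d_3(n)\chi(n)}{n^s}\,\Omega\Big(\frac n{q^{3/2}}\Big),
\end{equation}
with
\[
 \Omega(y)=\frac1{2\pi i}\int_{(2)}
 \frac{\Gamma((s+u+\kappa)/2)^3}{\Gamma((s+\kappa)/2)^3}\,
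 (\pi^{3/2}y)^{-u}\,\frac{du}u .
\]
Put $\Omega_1(y)=y\Omega'(y)$. Moving the contour shows that $\Omega(y)-1$ and
$\Omega_1(y)$ are $O(y^{1/4})$ for $y\le1$, and that $\Omega(y)$ and
$\Omega_1(y)$ are $O(y^{-100})$ for $y\ge1$.

We compare $P$ with the shorter sum
\[
 B(s)=\sum_{n\ge1}\frac{d_3(n)\chi(n)}{n^s}\,w_0(n),\qquad
 w_0(y)=\eta(y)\big(1-\eta(y/X)\big).
\]
The function $w_0$ is supported in $[1/2,X]$ and equals $1$ on $[1,X/2]$. To
make the coefficients independent of $q$, we write
\begin{multline*}
 P-B(s)=\sum_{n\le Q^{7/4}}\frac{d_3(n)\chi(n)}{n^s}
 \Big(\Omega\Big(\frac n{Q^{3/2}}\Big)-w_0(n)\Big)\\
 -\frac32\int_Q^q\sum_{n\le Q^{7/4}}\frac{d_3(n)\chi(n)}{n^s}\,
 \Omega_1\Big(\frac n{v^{3/2}}\Big)\frac{dv}v+O(1).
\end{multline*}
The coefficients of $\chi(n)$ in the first sum have squared norm
$O(\cL^8\log Z)$, as one sees by a dyadic dissection. Those in the second sum
have squared norm $O(\cL^8)$, uniformly for $Q\le v\le2Q$. We apply
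Lemma~\ref{lem:1}(ii) for each value of $\kappa$, together with Minkowski's
inequality in $v$, and obtain
\[
 \langle|P-B(s)|^2\rangle\ll\cL^{8+\eps}.
\]
Lemma~\ref{lem:1}(ii) also gives $\langle|B(s)|^2\rangle\ll\cL^{9+\eps}$. Put
$\Psi(s)=\cX(s)^{-3}B(s)^2$, so that
\[
 \big|B(s)+\cX(s)^3\overline{B(s)}\big|^2=2|B(s)|^2+2\Re\Psi(s).
\]
From \eqref{eq:5.1} and Cauchy's inequality we deduce that
\begin{equation}\label{eq:5.2}
 \Big\langle\Big||L(s,\chi)|^6-2|B(s)|^2-2\Re\Psi(s)\Big|\Big\rangle
 \ll\cL^{17/2+\eps}.
\end{equation}

The mean of $|B(s)|^2$ for each modulus is given by the Proposition, with
$W(y)=w_0(y)y^{-s}$ and $\lambda\ll\cL$. We have
\[
 \int_0^\infty w_0(y)^2\,\gamma\Big(\frac{\log y}{\log q}\Big)\frac{dy}y
 =\log q\int_0^{3/2}\gamma(c)\,dc+O(\log Z),
\]
and \eqref{eq:1.2} gives
\[
 9!\int_0^{3/2}\gamma(c)\,dc=\Big(\frac32\Big)^9
 -9\Big(\frac{84}{2^5}-\frac{56}{2^6}+\frac{24}{2^7}+\frac1{3\cdot2^9}\Big)
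 =21 .
\]
Since $|\cS|\gg Q/\cL$, a negligible function has mean absolute value $O(1)$
over $\cS$. Hence, uniformly for $|t|\le T_0$,
\begin{equation}\label{eq:5.3}
 \frac1{|\cS|}\sum_{q\in\cS}\bigg|\frac2{\phi^*(q)}\sumstar_{\chi\bmod q}
 |B(\tfrac12+it)|^2-\fM(q)\bigg|\ll\cL^{8+\eps}.
\end{equation}
Because $|\Psi(s)|=|B(s)|^2$ on the critical line, \eqref{eq:5.2} and
\eqref{eq:5.3} prove Theorem~\ref{thm:2}.

To prove Theorem~\ref{thm:1} we must show that $\Psi$ is small after
integration over $I$. It is holomorphic in $\Re s>0$. For $0<\sigma\le1/4$ and
$|t|\le T_0$ we have $\cX(\frac12-\sigma+it)^{-3}\ll Q^{-3\sigma}$, and
\[
 \sum_{n\le X}\frac{d_3(n)^2}{n^{1-2\sigma}}
 \ll\cL^8X^{2\sigma}\min(\cL,\sigma^{-1}).
\]
As $X^2\le Q^3$, Lemma~\ref{lem:1}(ii) yields
\[
 \big\langle|\Psi(\tfrac12-\sigma+it)|\big\rangle
 \ll\cL^{8+\eps}\min(\cL,\sigma^{-1}).
\]
By Cauchy's theorem, we may replace the segment $\frac12+iI$ by the segment
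$\frac14+iI$ and two horizontal segments of length $1/4$. This gives
\begin{equation}\label{eq:5.4}
 \bigg\langle\bigg|\frac1T\int_I\Psi(\tfrac12+it)\,dt\bigg|\bigg\rangle
 \ll(1+T^{-1})\cL^{8+\eps}.
\end{equation}
Averaging \eqref{eq:5.2} and \eqref{eq:5.3} over $t\in I$ and using
\eqref{eq:5.4}, we obtain Theorem~\ref{thm:1}. \qed

\begin{thebibliography}{99}

\bibitem{Bai} S. Baier, \emph{On the large sieve with sparse sets of moduli},
arXiv:math/0512228.

\bibitem{CLMR} V. Chandee, X. Li, K. Matom\"aki and M. Radziwi\l\l,
\emph{The sixth moment of Dirichlet $L$-functions at the central point},
arXiv:2409.01457.

\bibitem{CFKRS} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein
and N. C. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math.
Soc. (3) \textbf{91} (2005), 33--104.

\bibitem{CIS} J. B. Conrey, H. Iwaniec and K. Soundararajan, \emph{The sixth
power moment of Dirichlet $L$-functions}, Geom. Funct. Anal. \textbf{22}
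(2012), 1257--1288.

\bibitem{FG} J. B. Friedlander and D. A. Goldston, \emph{Variance of
distribution of primes in residue classes}, Quart. J. Math. Oxford (2)
\textbf{47} (1996), 313--336.

\bibitem{GV} D. A. Goldston and R. C. Vaughan, \emph{On the Montgomery--Hooley
asymptotic formula}, in: Sieve methods, exponential sums, and their
applications in number theory, Cambridge University Press, 1997, 117--142.

\bibitem{HS} A. J. Harper and K. Soundararajan, \emph{Lower bounds for the
variance of sequences in arithmetic progressions: primes and divisor
functions}, Q. J. Math. \textbf{68} (2017), 97--123.

\bibitem{HB} D. R. Heath-Brown, \emph{The fourth power mean of Dirichlet's
$L$-functions}, Analysis \textbf{1} (1981), 25--32.

\bibitem{Hux} M. N. Huxley, \emph{The large sieve inequality for algebraic
number fields. II}, Proc. London Math. Soc. (3) \textbf{21} (1970), 108--128.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory},
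American Mathematical Society, Providence, 2004.

\bibitem{KRRR} J. P. Keating, B. Rodgers, E. Roditty-Gershon and Z. Rudnick,
\emph{Sums of divisor functions in $\mathbb F_q[t]$ and matrix integrals},
Math. Z. \textbf{288} (2018), 167--198.

\bibitem{Ngu} D. T. Nguyen, \emph{Variance of the $k$-fold divisor function in
arithmetic progressions for individual modulus}, arXiv:2205.02354.

\bibitem{RS} B. Rodgers and K. Soundararajan, \emph{The variance of divisor
sums in arithmetic progressions}, Forum Math. \textbf{30} (2018), 269--293.

\bibitem{Sou} K. Soundararajan, \emph{The fourth moment of Dirichlet
$L$-functions}, in: Analytic number theory, Clay Math. Proc. \textbf{7},
American Mathematical Society, 2007, 239--246.

\bibitem{Wol} D. Wolke, \emph{On the large sieve with primes}, Acta Math.
Acad. Sci. Hungar. \textbf{22} (1971/72), 239--247.

\bibitem{You} M. P. Young, \emph{The fourth moment of Dirichlet
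$L$-functions}, Ann. of Math. (2) \textbf{173} (2011), 1--50.

\end{thebibliography}

\end{document}
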